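\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[margin=3cm]{geometry}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\flag}{flag}
\DeclareMathOperator{\as}{as}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\PP}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathds 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exact variance asymptotics for random polytopes in non-simple and non-smooth convex bodies}
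\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the asymptotic covariance matrix of the face numbers and the volume of a random polytope for three classes of convex bodies in $\R^d$. In any polytope, simple or not, it is a universal matrix times the number of flags. In any convex body, without smoothness assumptions, the limit at the scale $n^{(d-1)/(d+1)}$ is a universal matrix times the affine surface area. In any semialgebraic or subanalytic body, a non-zero limit exists at a scale $n^\alpha\log^\beta n$. The results cover Poisson and binomial samples, and the Dehn--Sommerville equations are the only degeneracies of these matrices.

\medskip\noindent\textit{Keywords:} random polytopes, variance asymptotics, score functions, flags, affine surface area, subanalytic sets
\end{abstract}

\section{Introduction}

The convex hull of $n$ independent uniform points in a convex body $K\subseteq\R^d$ is a basic model of stochastic geometry \citep{RS}. It is usually summarized by its face numbers and by the volume of the part of $K$ that it misses. The means of these statistics reflect the boundary of $K$ in a precise way. When $K$ is a polytope, they are asymptotically proportional to the number of flags of $K$ \citep{BB,Re1}. For an arbitrary body, the suitably scaled mean missed volume converges to a multiple of the affine surface area \citep{Sch94}.

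The corresponding problem for variances goes back to the survey of \citet[p.~1431]{WW}. Planar limits were obtained by \citet{Gro}. The order of the variance was found for smooth bodies by \citet{Re2}, for polytopes by \citet{BR1}, and for all planar bodies by \citet{Par}. In higher dimensions, limits were established for the ball \citep{CSY}, for bodies with a $C^3$ boundary of positive curvature \citep{CY14}, and for Poisson samples in \emph{simple} polytopes \citep{CY17}. As far as we know, these are the most general results available. They rest on explicit scaling transformations, and \citet[Sec.~1, Remark (vi)]{CY17} leave open whether the variance in a general polytope is additive over flags.

Theorem~\ref{thm:poly} below answers this question affirmatively. Theorem~\ref{thm:as} is the second order counterpart of Sch\"utt's theorem and holds for every convex body. Many familiar bodies, such as circular cylinders and cones, are not polytopes and have affine surface area zero. Theorem~\ref{thm:sub} gives exact asymptotics for all such bodies that are semialgebraic or subanalytic. This appears to be new even for the mean.

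Our approach has parallels with the work of \citet{BS} on the empirical $K$-function of a point process $\PP$ in a growing window $W_n$. They express the statistic through a score function $\xi$ as
\[
\sum_{x\in\PP\cap W_n}\xi(x,\PP\cap W_n),
\]
which makes its limiting covariance a local quantity of the process in infinite volume. A separate variance estimate disposes of the terms affected by the edge of the window. Non-degeneracy follows, as in \citet{XY}, because prescribed local configurations can be realized. For the convex hull, we likewise use scores for the mean and realizable configurations for non-degeneracy, while the covariance is expressed through add-one costs. Here all contributions come from the edge, so the infinite volume limit is taken after an affine change of coordinates that depends on the point. The terms to be discarded come from points exceptionally close to the boundary, whose scores can be large and dependent over long distances. We control them by an almost orthogonality inequality for caps, which takes the place of decay of correlations.

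Section~\ref{sec:model} introduces the statistics and their score functions, and Section~\ref{sec:classes} the three classes of bodies. The results are stated in Section~\ref{sec:main} and proved in Sections~\ref{sec:proofs}--\ref{sec:rest}. Appendix~\ref{app} collects elementary facts on convex sets.

\section{Random polytopes}\label{sec:model}

Let $d\ge2$. We write $|A|$ for volume, $B_r$ for the closed ball of radius $r$ around the origin, $\omega_d=|B_1|$, and $\X(A)$ for the number of points of $\X$ in $A$. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line.

For a convex body $W$ and a finite set $\X\subseteq W$, define $F(\X)=(F_0(\X),\dots,F_d(\X))$ by
\[
F_k(\X)=f_k(\conv\X)\quad(0\le k<d),\qquad F_d(\X)=|W\setminus\conv\X|,
\]
where $f_k$ counts $k$-dimensional faces. Fix a convex body $K$ with $|K|=1$ and put $W_n=n^{1/d}K$. Let $\PP$ be a Poisson process of intensity one on $\R^d$. We consider two samples in $W_n$: the Poisson sample $\PP_n=\PP\cap W_n$, and the binomial sample $\mathcal B_n$ of $n$ independent uniform points. Thus $F_d$ is $n$ times the volume missed in $K$.

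Suppose that $x\notin\X$ and that $\X\cup\{x\}$ is in general position. For $k<d$, let the score $\xi_k(x,\X)$ be $1/(k+1)$ times the number of $k$-faces of $\conv(\X\cup\{x\})$ having $x$ as a vertex. Let $\xi_d(x,\X)=\one_{\{x\notin\conv\X\}}$. Then
\begin{equation}\label{eq:scores}
F_k(\X)=\sum_{x\in\X}\xi_k(x,\X\setminus\{x\})\quad(k<d),\qquad F_d(\X)=\int_W\xi_d(x,\X)\dd x .
\end{equation}
We also use the add-one costs $D_xF_k(\X)=F_k(\X\cup\{x\})-F_k(\X)$, which do not depend on $W$. For a $d$-point set $\Phi\subseteq\X$, let $H_\Phi$ be the closed half-space that contains $x$ and has $\Phi$ on its boundary. Let $\V(x,\X)$ be the collection of all $\Phi$ with $\X\cap\inte H_\Phi=\emptyset$.

\begin{lem}\label{lem:vis}
If $\X$ has at least $d+1$ points, then $\xi_k(x,\X)$ and $D_xF_k(\X)$ are determined by $x$ and $\V(x,\X)$. For $x\in W$, their absolute values are at most $C\sum_{\Phi\in\V(x,\X)}(1+|W\cap H_\Phi|)$.
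\end{lem}

\begin{proof}
The members of $\V(x,\X)$ span the facets of $\conv\X$ visible from $x$. If there are none, all the quantities vanish. Otherwise, say that a $(d-2)$-face is on the horizon if it lies in exactly one visible facet. By the beneath--beyond theorem \citep[Sec.~5.2]{Gru}, adding $x$ destroys those faces of visible facets that lie in no horizon face. It creates $\{x\}$ and the pyramids with apex $x$ over the faces of horizon faces. The added region is the union of the simplices $\conv(\Phi\cup\{x\})\subseteq W\cap H_\Phi$.
\end{proof}

Let $\X\subseteq L$ and $A\subseteq L$. Suppose that $L\cap H\subseteq A$ for every closed half-space $H\ni x$ whose interior misses $\X\cap A$. Then
\begin{equation}\label{eq:local}
\V(x,\X)=\V(x,\X\cap A),
\end{equation}
because $L\cap H_\Phi\subseteq A$ for every $\Phi$ in either collection.

To pass to infinite volume, let $\LL$ be the space of closed convex sets, bounded or not, with the origin in their interior. We write $L_n\to L$ if $|(L_n\triangle L)\cap B_R|\to0$ for all $R$. By Blaschke's selection theorem, $\LL_r=\{L\in\LL:B_r\subseteq L\}$ is compact, and every convergent sequence in $\LL$ lies eventually in some $\LL_r$. A function on $\LL$ is \emph{invariant} if it is unchanged by linear maps of determinant $\pm1$. An example is the depth
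\[
v(L)=\min\{|L\cap H|: H\text{ a closed half-space containing }0\}\in(0,\infty],
\]
which is continuous by Lemma~\ref{lem:app}(d). When a convex body $W$ is understood, we write $v(x)=v(W-x)$ and use notation such as $W(v\le t)=\{x\in W:v(x)\le t\}$. This set is the \emph{wet part} of \citet{BL}. We put
\[
m(W)=|W(v\le1)|,
\]
and note that $m(W)\ge1$ if $|W|\ge1$.

For bounded $L\in\LL$, set $\xi_k(L)=\xi_k(0,\PP\cap L)$ and $D_k(L)=D_0F_k(\PP\cap L)$. The following stabilization property, in the spirit of \citet{PY}, is proved in Section~\ref{sec:cont}.

\begin{prop}\label{prop:cont}
The maps $L\mapsto\xi_k(L)$ and $L\mapsto D_k(L)$ extend to continuous maps from $\LL$ to $L^2(\Prob)$, with norms at most $C(1+1/v(L))$.
\end{prop}

Let $\mathcal R$ be the operator on square integrable functions of $\PP$ that multiplies the Wiener--It\^o chaos of order $q\ge0$ by $1/(q+1)$. It is a self-adjoint contraction, and $\E[Y\,\mathcal RY]>0$ unless $Y=0$. Define a vector $\mu(L)$ and a positive semidefinite matrix $\gamma(L)$ by
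\[
\mu_k(L)=\E\,\xi_k(L),\qquad\gamma_{kl}(L)=\E\big[D_k(L)\,\mathcal RD_l(L)\big],\qquad 0\le k,l\le d.
\]
Both are continuous and invariant. The chaos expansion gives $\Cov(G,G')=\int\E[D_xG\;\mathcal RD_xG']\dd x$ whenever $G,G'$ and their add-one costs are square integrable \citep[Chaps.~18 and 20]{LP}. Together with \eqref{eq:scores} and the Mecke formula, this yields for every convex body $W$
\begin{equation}\label{eq:density}
\E F(\PP\cap W)=\int_W\mu(W-x)\dd x,\qquad\Cov F(\PP\cap W)=\int_W\gamma(W-x)\dd x .
\end{equation}

\section{Classes of convex bodies}\label{sec:classes}

For each class, we recall the published result on which the proof will draw.

\subsection{Polytopes}

A flag of a polytope $K$ is a chain of faces $G_0\subset\dots\subset G_{d-1}$ with $\dim G_i=i$. Let $\flag(K)$ be the number of flags. By \citet{Sch91} and \citet{BB}, for $|K|=1$ and $\eps\to0$,
\begin{equation}\label{eq:wetpoly}
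|K(v\le\eps)|=(1+o(1))\,\frac{\flag(K)}{d!\,d^{d-1}}\;\eps\log^{d-1}(1/\eps).
\end{equation}
The infinite volume models for this class are the orthants $O_t=[-t^{1/d},\infty)^d$, $t>0$. They have depth $v(O_t)=t\,d^d/d!$.

\subsection{Arbitrary convex bodies}

By Alexandrov's theorem, the boundary of a convex body $K$ has a second order Taylor expansion at almost every point $z$, and hence a Gauss curvature $\kappa(z)$. The affine surface area is $\as(K)=\int_{\partial K}\kappa(z)^{1/(d+1)}\dd z$. \citet{SW} proved for every convex body that
\begin{equation}\label{eq:wetas}
\lim_{\eps\to0}\eps^{-2/(d+1)}|K(v\le\eps)|=\frac12\Big(\frac{d+1}{\omega_{d-1}}\Big)^{2/(d+1)}\as(K).
\end{equation}
The models are now the paraboloids $Q_t=\{(y',y_d):y_d\ge|y'|^2/2-t\}$, $t>0$. They have depth $v(Q_t)=\omega_{d-1}(2t)^{(d+1)/2}/(d+1)$.

\subsection{Subanalytic bodies}

We refer to \citet{DM} for globally subanalytic sets and functions. They include all semialgebraic sets and all compact subanalytic sets, and they are closed under first order definitions. Cylinders and cones over balls, finite intersections of ellipsoids, and bounded spectrahedra are examples.

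Let $f:[1,\infty)\times\R^d\to\R$ be globally subanalytic, with $f(n,\cdot)$ integrable for each real $n\ge1$. By \citet{CLR} and \citet[Thm.~1.3]{CM}, $\int f(n,x)\dd x$ is a polynomial in globally subanalytic functions of $n$ and in logarithms of positive functions of this kind. A globally subanalytic function of one variable has a convergent Puiseux expansion at infinity. The integral is therefore a polynomial in $\log n$ whose coefficients are Puiseux series. Consequently, it either vanishes for large $n$ or satisfies
\begin{equation}\label{eq:puiseux}
\int f(n,x)\dd x=(a+o(1))\,n^\alpha\log^\beta n
\end{equation}
with $a\ne0$, $\alpha\in\mathbb Q$ and an integer $\beta\ge0$.

\section{Main results}\label{sec:main}

In this section $|K|=1$, and $\X_n$ is either $\PP_n$ or $\mathcal B_n$. The limits are the same for the two samples. We define
\begin{align*}
\mu^O&=\frac1{d!(d-1)!}\int_0^\infty\mu(O_t)\dd t,&\Sigma^O&=\frac1{d!(d-1)!}\int_0^\infty\gamma(O_t)\dd t,\\
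\mu^Q&=\int_0^\infty\mu(Q_t)\dd t,&\Sigma^Q&=\int_0^\infty\gamma(Q_t)\dd t.
\end{align*}
These depend only on $d$. The proofs show that the integrals converge absolutely.

\begin{thm}\label{thm:poly}
For every polytope $K$,
\[
\lim_{n\to\infty}\frac{\E F(\X_n)}{\log^{d-1}n}=\flag(K)\,\mu^O,\qquad
\lim_{n\to\infty}\frac{\Cov F(\X_n)}{\log^{d-1}n}=\flag(K)\,\Sigma^O .
\]
\end{thm}

The first limit is known \citep{BB,Re1}. A simple polytope has $d!\,f_0(K)$ flags, so the diagonal entries of the second limit recover Theorems 3 and 4 of \citet{CY17}.

\begin{thm}\label{thm:as}
For every convex body $K$,
\[
\lim_{n\to\infty}\frac{\E F(\X_n)}{n^{(d-1)/(d+1)}}=\as(K)\,\mu^Q,\qquad
\lim_{n\to\infty}\frac{\Cov F(\X_n)}{n^{(d-1)/(d+1)}}=\as(K)\,\Sigma^Q .
\]
\end{thm}

\begin{thm}\label{thm:sub}
For every subanalytic convex body $K$, there are a rational number $\alpha\in[0,\frac{d-1}{d+1}]$ and an integer $\beta\ge0$ such that $m(W_n)$ has order $n^\alpha\log^\beta n$ and the finite limits
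\[
\mu^K=\lim_{n\to\infty}\frac{\E F(\X_n)}{n^\alpha\log^\beta n},\qquad
\Sigma^K=\lim_{n\to\infty}\frac{\Cov F(\X_n)}{n^\alpha\log^\beta n}
\]
exist.
\end{thm}

Let $\NN$ be the space of all $a\in\R^{d+1}$ such that $a_d=0$ and $\sum_{k<d}a_kf_k$ is constant on simplicial $d$-polytopes. It is spanned by the Dehn--Sommerville equations and has dimension $d-\lfloor d/2\rfloor$ \citep[Sec.~9.2]{Gru}.

\begin{thm}\label{thm:rank}
The vectors $\mu^O,\mu^Q,\mu^K$ have positive entries. The matrices $\Sigma^O,\Sigma^Q,\Sigma^K$ have kernel $\NN$. In particular, they have rank $\lfloor d/2\rfloor+1$ and positive diagonal entries.
\end{thm}

\subsection{Consequences and discussion}

The correlation matrix of $F(\X_n)$ and the ratios $\Var F_k(\X_n)/\E F_k(\X_n)$ thus have one limit shared by all polytopes, and one shared by all bodies with $\as(K)>0$. Theorem~\ref{thm:poly} also makes the scaling in the central limit theorem of \citet{BR2} explicit for every polytope. We further obtain an extremal property.

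\begin{cor}
Let $0\le k\le d$. If $K$ is not an ellipsoid, then for large $n$ the variance of $F_k(\X_n)$ is smaller than for the ball. If $K$ is a polytope other than a simplex, then for large $n$ it is larger than for the simplex.
\end{cor}

\begin{proof}
Among bodies of volume one, ellipsoids are the only maximizers of $\as$ \citep{Hug}. By induction over facets, $\flag(K)\ge(d+1)!$, with equality only for simplices. Now apply Theorems~\ref{thm:poly}, \ref{thm:as} and \ref{thm:rank}.
\end{proof}

Some assumption on $K$ is needed in Theorem~\ref{thm:sub}. For most convex bodies, the mean missed volume oscillates between almost the polytopal order and almost the smooth order \citep{BL}. Planar bodies with every intermediate power are constructed by \citet{TW}. We do not obtain closed forms for the limiting matrices or rates of convergence.

\section{Proof of Theorems \ref{thm:poly}--\ref{thm:rank}}\label{sec:proofs}

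The main estimate says that only points of depth comparable to one contribute to \eqref{eq:density}, uniformly in the body.

\begin{prop}\label{prop:tail}
Let $g$ be an entry of $\mu$ or $\gamma$. For every convex body $W$ with $|W|\ge1$ and every $\delta\in(0,1]$,
\[
\int_{W(v\le\delta)\cup W(v\ge1/\delta)}|g(W-x)|\dd x\le C\delta^c\,m(W)+Ce^{-c|W|}.
\]
In particular, $\int_W|g(W-x)|\dd x\le Cm(W)$.
\end{prop}

We also need a lower bound, which for coordinate vectors $a$ is due to \citet{BR1}, and a comparison of the two samples.

\begin{prop}\label{prop:lower}
For every $a\in\R^{d+1}\setminus\NN$ there is $c_a>0$ such that all convex bodies with $|W|\ge1$ satisfy
$\Var\langle a,F(\PP\cap W)\rangle\ge c_a\,m(W)$ and $\E F_k(\PP\cap W)\ge c\,m(W)$.
\end{prop}

\begin{lem}\label{lem:depois}
For integers $n>2d$, the samples can be coupled so that $\E(F_k(\PP_n)-F_k(\mathcal B_n))^2\le Cn^{-1/d}m(W_n)$ for all $k$.
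\end{lem}

These three statements are proved in Sections~\ref{sec:tail} and \ref{sec:rest}. We deduce the theorems first. By Lemma~\ref{lem:depois}, Proposition~\ref{prop:tail} and the Cauchy--Schwarz inequality, the means and covariances for the two samples differ by $o(m(W_n))$. In each theorem $m(W_n)$ is at most of the order of the normalizing sequence, so it suffices to treat $\PP_n$. For an invariant function $g$, put
\[
I_n(g)=\int_{W_n}g(W_n-x)\dd x=n\int_Kg\big(n^{1/d}(K-x)\big)\dd x .
\]
By \eqref{eq:density}, we have to study $I_n(g)$ for the entries $g$ of $\mu$ and $\gamma$.

\subsection{Polytopes and affine surface area}

\begin{lem}\label{lem:transfer}
Let $b_n\to\infty$ and $\lambda\ge0$, and let $(L_t)_{t>0}$ be either $(O_t)$ or $(Q_t)$. Assume that
\begin{itemize}
\item[(i)] $\liminf_nI_n(h)/b_n\ge\lambda\int_0^\infty h(L_t)\dd t$ for all invariant, lower semicontinuous functions $h\ge0$;
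\item[(ii)] $|W_n(v\le T)|/b_n\to\lambda\,|\{t:v(L_t)<T\}|$ for all $T>0$.
\end{itemize}
Let $g$ be an entry of $\mu$ or $\gamma$. If $\lambda>0$, then $t\mapsto g(L_t)$ is integrable and $I_n(g)/b_n\to\lambda\int_0^\infty g(L_t)\dd t$. If $\lambda=0$, then $I_n(g)/b_n\to0$.
\end{lem}

\begin{proof}
By (ii), $m(W_n)/b_n$ is bounded, and it tends to zero if $\lambda=0$. That case therefore follows from Proposition~\ref{prop:tail}.

Let $\lambda>0$. Take continuous functions $\chi_\delta$ with $\one_{[\delta,1/\delta]}\le\chi_\delta\le\one_{[\delta/2,2/\delta]}$. Let $h$ be $g\chi_\delta(v)$ or $|g|\chi_\delta(v)$. By Proposition~\ref{prop:cont}, $h$ is continuous, invariant and bounded by some $M$. For $T>2/\delta$, the functions $M\one_{\{v<T\}}\pm h$ are non-negative and lower semicontinuous, and
\[
\pm I_n(h)\ge I_n\big(M\one_{\{v<T\}}\pm h\big)-M|W_n(v\le T)|.
\]
Using (i) and (ii) with both signs gives $I_n(h)/b_n\to\lambda\int h(L_t)\dd t$.

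For $h=|g|\chi_\delta(v)$, this limit is bounded uniformly in $\delta$ by Proposition~\ref{prop:tail}. Hence $g(L_t)$ is integrable by Fatou's lemma. For $h=g\chi_\delta(v)$, the same proposition shows that $\limsup_n|I_n(g)-I_n(h)|/b_n=O(\delta^c)$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
We apply Lemma~\ref{lem:transfer} with $L_t=O_t$, $b_n=\log^{d-1}n$ and $\lambda=\flag(K)/(d!(d-1)!)$. Since $|W_n(v\le T)|=n|K(v\le T/n)|$, condition (ii) follows from \eqref{eq:wetpoly} and the value of $v(O_t)$.

For (i), we decompose $K$ by flags, as in \citet{Sch91} and \citet{BB}. Choose a point in the relative interior of every face. For a flag $G_0\subset\dots\subset G_{d-1}$ and $G_d=K$, let $z_i$ be the point chosen in $G_i$. The simplices $S=\conv\{z_0,\dots,z_d\}$ of different flags have disjoint interiors. Fix one flag and introduce coordinates $y$ by
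\[
x=z_0+\sum_{i=1}^dy_i(z_i-z_{i-1}).
\]
Then $S=\{1\ge y_1\ge\dots\ge y_d\ge0\}$ and $\mathrm dx=J\dd y$ for a constant $J>0$. Let $K'$ denote $K$ in these coordinates.

Suppose that $y_1\to0$ and $y_{i+1}/y_i\to0$ for $i<d$. We claim that the sets
\[
K'_y=\{w:(w_1y_1,\dots,w_dy_d)\in K'\}
\]
converge to $[0,\infty)^d$, in the sense that their indicator functions converge almost everywhere. If all $w_i>0$, then $(w_iy_i)_i$ eventually lies in $S$. Suppose instead that $w_i<0$ for some $i$. Take an affine function $\ell\ge0$ on $K$ that vanishes there exactly on $G_{i-1}$. It is zero at $z_0,\dots,z_{i-1}$ and positive at $z_i$, so it has the form $\sum_{l\ge i}e_ly_l$ with $e_i>0$. Its value at $(w_ly_l)_l$ is $y_i(e_iw_i+o(1))$, which is eventually negative. This proves the claim.

Now substitute $y_i=n^{-s_i}$ for $i<d$, and $t=nJy_1\cdots y_d$. Then
\[
n\dd x=\log^{d-1}n\;\mathrm ds_1\cdots\mathrm ds_{d-1}\dd t .
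\]
Fix $t>0$ and $s$ in the set
\[
\Delta=\{0<s_1<\dots<s_{d-1}<1-s_1-\dots-s_{d-1}\},
\]
which has volume $1/(d!(d-1)!)$. As $n\to\infty$, the point $x$ lies eventually in $S$, and the claim applies. The set $t^{1/d}(K'_y-(1,\dots,1))$ is the image of $K-x$ under a linear map of determinant $\pm n$, and it converges to $O_t$. By invariance and lower semicontinuity,
\[
\liminf_n h\big(n^{1/d}(K-x)\big)\ge h(O_t).
\]
Fatou's lemma on $\Delta\times(0,\infty)$ and summation over the flags give (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:as}]
Take $L_t=Q_t$, $b_n=n^{(d-1)/(d+1)}$ and $\lambda=\as(K)$. Condition (ii) follows from \eqref{eq:wetas} and the value of $v(Q_t)$. For (i), assume that $0\in\inte K$, and let $N(z)$ be the outer unit normal at $z\in\partial K$. Then
\[
I_n(h)=n\int_{\partial K}\int_0^1h\big(n^{1/d}(K-(1-s)z)\big)(1-s)^{d-1}\langle z,N(z)\rangle\dd s\dd z .
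\]
Since $h\ge0$, we may keep only the points $z$ with a second order expansion and $\kappa(z)>0$. Fix such a point, and use orthonormal coordinates with $e_d=-N(z)$. Near the origin, $K-z$ is the epigraph of a function $\frac12\langle Ay',y'\rangle+o(|y'|^2)$ with $\det A=\kappa(z)$. Put
\[
\sigma=n^{2/(d+1)}\kappa(z)^{-1/(d+1)},\qquad T_n(y',y_d)=(\sigma^{1/2}A^{1/2}y',\sigma y_d).
\]
Then $\det T_n=n$, and $T_n(K-z)$ converges to $\{y_d\ge|y'|^2/2\}$. Substitute $s=t/(\sigma\langle z,N(z)\rangle)$. For fixed $t$, the vector $T_n(-sz)$ has last coordinate $t$ and other coordinates $O(\sigma^{-1/2})$. Hence $T_n(K-(1-s)z)\to Q_t$. Moreover,
\[
n\langle z,N(z)\rangle\dd s=b_n\,\kappa(z)^{1/(d+1)}\dd t .
\]
Fatou's lemma gives (i). The integrability of $\mu(Q_t)$ and $\gamma(Q_t)$ follows by taking $K$ to be a ball.
\end{proof}

\subsection{Subanalytic bodies and non-degeneracy}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
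For $x\in\inte K$, let $\theta(x)$ be the largest volume of a centred ellipsoid in $K-x$. This ellipsoid is unique. Let $M_x$ be the positive definite matrix of determinant one that maps it to a ball. Both $\theta$ and $x\mapsto M_x$ are globally subanalytic, since they have first order definitions in terms of $K$. Put
\[
L_{n,x}=n^{1/d}M_x(K-x),\qquad S_{n,T}=\{x\in\inte K:1/T\le n\theta(x)\le T\}.
\]
By Lemma~\ref{lem:app}(c), $n\theta(x)$ is comparable to the depth of $n^{1/d}x$ in $W_n$. Lemma~\ref{lem:count}(i) below therefore gives a $T_0$ such that
\[
\tfrac12m(W_n)\le n|S_{n,T}|\le C_T\,m(W_n)\qquad\text{for }T\ge T_0 .
\]
Applying \eqref{eq:puiseux} to $n|S_{n,T_0}|$, we find that $m(W_n)$ has order $b_n=n^\alpha\log^\beta n$. The bounds on $\alpha$ follow from $m(W_n)\ge1$ and \eqref{eq:wetas}.

Fix $T\ge T_0$, and define $r$ by $\omega_dr^d=1/T$. Then $L_{n,x}\in\LL_r$ for $x\in S_{n,T}$. For a continuous function $p$ on $\LL_r$, set
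\[
J_{n,T}(p)=\frac n{b_n}\int_{S_{n,T}}p(L_{n,x})\dd x .
\]
These linear functionals are bounded in the supremum norm, uniformly for $n\ge2$.

Suppose first that $p(L)$ is a polynomial in finitely many distances $\dist(y_i,L)$, with $y_i\in\R^d$. Then $n\,p(L_{n,x})\one_{S_{n,T}}(x)$ is globally subanalytic in $(n,x)$. By \eqref{eq:puiseux}, $J_{n,T}(p)$ is eventually zero or is asymptotic to a constant times $n^{\alpha'}\log^{\beta'}n$ for some exponents $\alpha',\beta'$. Since it is bounded, it converges.

Such polynomials form an algebra of continuous functions on the compact space $\LL_r$. This algebra contains the constants and separates points. By the Stone--Weierstrass theorem, $J_{n,T}(p)$ converges for every continuous $p$, in particular for every entry $g$ of $\mu$ or $\gamma$. Invariance of $g$ and Proposition~\ref{prop:tail} give
\[
\limsup_n|I_n(g)/b_n-J_{n,T}(g)|=O(T^{-c}).
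\]
Letting $T\to\infty$ shows that $I_n(g)/b_n$ converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Consider a simplex for $\Sigma^O$, a ball for $\Sigma^Q$, and the given body for $\Sigma^K$. In each case $m(W_n)$ has exactly the order of the normalizing sequence. By Proposition~\ref{prop:lower}, the limiting means are positive, and the limiting quadratic form is positive outside $\NN$. If $a\in\NN$, then $\langle a,F(\PP_n)\rangle$ is bounded, and it is constant on the event $\{\PP(W_n)>d\}$. Its variance therefore tends to zero. Finally, no coordinate vector belongs to $\NN$.
\end{proof}

\section{Proof of Proposition \ref{prop:tail}}\label{sec:tail}

Throughout this section, $W$ is an arbitrary convex body and $m=m(W)$. We first construct a countable family of caps and then prove an almost orthogonality inequality for it. Finally, we dominate the scores and add-one costs by sums over this family.

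\subsection{Background on cap coverings}

A \emph{cap} is a set $W\cap H$, where $H$ is a closed half-space meeting $\inte W$. The construction below is a version, at all scales simultaneously, of the economic cap covering of \citet{BL}. Related comparisons between caps and polar volumes are used by \citet{AAFM}.

We identify an affine function $u(x)=u^0+\langle\bar u,x\rangle$ with the point $(u^0,\bar u)\in\R^{d+1}$. Lebesgue measure on these functions does not depend on the choice of origin in $\R^d$. Let $\mathcal U$ be the set of affine functions with $\min_Wu=1$. Every closed half-space meeting $\inte W$ equals $\{u\le2\}$ for some $u\in\mathcal U$. Choose a maximal family $(u_j)$ in $\mathcal U$ subject to
\[
\max_W|\log(u_j/u_k)|>\log(5/4)\qquad\text{for }j\ne k .
\]
Define
\[
A_j=W(u_j\le3),\qquad A_j^-=W(u_j\le\tfrac32),\qquad U_j=\{u:|u-u_j|<u_j/10\text{ on }W\}.
\]
Lemma~\ref{lem:app}(a) gives $|A_j|\le4^d|A_j^-|$. Also $v\le|A_j|$ on $A_j$.

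\begin{lem}\label{lem:net}
\begin{itemize}
\item[(i)] For every cap $W\cap H$ there is a $j$ with $A_j^-\subseteq\inte H$ and $W\cap H\subseteq A_j$. In particular, $|W\cap H|\le|A_j|\le4^d|W\cap H|$.
\item[(ii)] The sets $U_j$ are open and pairwise disjoint, and $|U_j|\ge c/|A_j|$. In particular, the family is countable.
\item[(iii)] For $x\in\inte W$, we have $\sum_j\one_{A_j}(x)/|A_j|\le C/v(x)$.
\item[(iv)] There is $c_0=c_0(d)>0$ such that the sets $E_j=\{x\in A_j^-:v(x)\ge c_0|A_j|\}$ satisfy $|E_j|\ge c|A_j|$ and $\sum_j\one_{E_j}\le C$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $H=\{u\le2\}$. By maximality, $\frac45u_j\le u\le\frac54u_j$ on $W$ for some $j$. Then $u_j\le5/2$ on $W\cap H$, and $u\le15/8$ on $A_j^-$.

(ii) If $U_j$ meets $U_k$, then $u_j/u_k$ and $u_k/u_j$ are at most $11/9<5/4$ on $W$, so $j=k$. Next, take $x_j\in W$ with $u_j(x_j)=1$. For $z\in W$, the point $x_j+(z-x_j)/u_j(z)$ lies in $A_j$. By Lemma~\ref{lem:app}(e), $A_j-A_j$ lies in a centred ellipsoid $E$ with $|E|\le C|A_j|$. If $|a|<1/20$ and $w\in E^\circ/20$, then
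\[
|a+\langle w,z-x_j\rangle|<u_j(z)/10\qquad\text{for all }z\in W .
\]
Hence $|U_j|\ge c|E^\circ|\ge c/|A_j|$.

(iii) If $x\in A_j$, then every $u\in U_j$ is positive on $W$ and has $u(x)\le4$. Such a function has the form $z\mapsto t(1-\langle w,z-x\rangle)$ with $0<t\le4$ and $w\in(W-x)^\circ$. The set of these functions has measure $4^{d+1}|(W-x)^\circ|/(d+1)$. This is at most $C/v(x)$ by Lemma~\ref{lem:app}(c). Now use (ii).

(iv) Lemma~\ref{lem:app}(b) gives $|E_j|\ge|A_j^-|/2$ when $c_0$ is small. Since $\one_{E_j}(x)\le\one_{A_j}(x)v(x)/(c_0|A_j|)$, the overlap bound follows from (iii).
\end{proof}

\begin{lem}\label{lem:count}
Assume that $|W|\ge1$.
\begin{itemize}
\item[(i)] $|W(v\le t)|$ is at most $Ct^{1/d}m$ for $t\le1$, and at most $Ct^2m$ for $t\ge1$.
\item[(ii)] For $t\le1$, we have $\sum_{j:|A_j|\le t}|A_j|\le Ct^{1/d}m$.
\item[(iii)] For $\eta>0$ and $T\ge0$, we have $\sum_{j:|A_j|\ge T}|A_j|e^{-\eta|A_j|}\le C_\eta e^{-\eta T/2}m$.
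\end{itemize}
\end{lem}

\begin{proof}
For $t\ge1$, let $N(t)$ be the number of $j$ with $1\le|A_j|\le t$. Each such $A_j$ contains a cap of volume one. By Lemma~\ref{lem:app}(b), at least half of that cap lies in $W(c\le v\le1)$. Lemma~\ref{lem:net}(iii) gives
\begin{equation}\label{eq:N}
N(t)\le2\int_{W(c\le v\le1)}\sum_{j:|A_j|\le t}\one_{A_j}(x)\dd x\le Ctm .
\end{equation}
Every point of $W(v\le1)$ lies in a cap of volume exactly one, and hence in some $A_j$ with $1\le|A_j|\le4^d$. Applying Lemma~\ref{lem:app}(b) to these $N(4^d)$ sets proves (i) for $t\le1$. For $t\ge1$, the set $W(1\le v\le t)$ is covered by the $A_j$ with $1\le|A_j|\le4^dt$, so (i) follows from \eqref{eq:N}.

If $|A_j|\le t$, then $E_j\subseteq W(v\le t)$. Thus (ii) follows from (i) and Lemma~\ref{lem:net}(iv). Finally, (ii) and \eqref{eq:N} for dyadic $t$ show that $\sum_j|A_j|e^{-\eta|A_j|/2}\le C_\eta m$, which implies (iii).
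\end{proof}

\subsection{Almost orthogonality of caps}

A point close to the boundary may belong to very many caps of the same size. The next lemma shows that, in mean square, the caps behave as if they were disjoint. Its proof adapts the rotation of contours by which \citet{FR} derived Hilbert's inequality.

\begin{lem}\label{lem:bessel}
For all numbers $a_j\ge0$,
\[
\int_W\Big(\sum_ja_ju_j(x)^{-(d+1)}\Big)^2\dd x\le C\sum_ja_j^2|A_j| .
\]
The same bound holds with $\one_{A_j}$ in place of $u_j^{-(d+1)}$.
\end{lem}

\begin{proof}
The second assertion follows from $\one_{A_j}\le3^{d+1}u_j^{-(d+1)}$. For the first, we may assume that only finitely many $a_j$ are non-zero. Choose smooth probability densities $\psi_j$ with compact support in $U_j$ and $\int\psi_j^2\le2/|U_j|$. Put $\psi=\sum_ja_j\psi_j$. By Lemma~\ref{lem:net}(ii),
\begin{equation}\label{eq:psi}
\int_{\R^{d+1}}\psi^2\le C\sum_ja_j^2|A_j| .
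\end{equation}
For $x\in W$, consider the entire function
\[
\varphi_x(\zeta)=\int_{\R^{d+1}}e^{-\zeta u(x)}\psi(u)\dd u .
\]
We have $u(x)>0$ on the support of $\psi$. Repeated integration by parts in $u^0$ therefore shows that $\varphi_x$ decays faster than any power of $|\zeta|$ in the closed right half-plane. Cauchy's theorem for $\varphi_x(\zeta)^2\zeta^d$ in the first quadrant gives
\[
\int_0^\infty\varphi_x(t)^2t^d\dd t=i^{d+1}\int_0^\infty\varphi_x(it)^2t^d\dd t\le\int_0^\infty|\hat\psi(t,tx)|^2t^d\dd t,
\]
where $\hat\psi$ is the Fourier transform on $\R^{d+1}$. The map $(t,x)\mapsto(t,tx)$ is injective for $t>0$ and has Jacobian $t^d$. By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int_W\int_0^\infty\varphi_x(t)^2t^d\dd t\dd x\le(2\pi)^{d+1}\int\psi^2 .
\end{equation}
On the other hand, $\varphi_x(t)\ge\sum_ja_je^{-2tu_j(x)}$ for $t>0$. Since $u_j,u_k\ge1$ on $W$, we have $u_j+u_k\le2u_ju_k$ there. Hence
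\[
\int_0^\infty\varphi_x(t)^2t^d\dd t\ge\sum_{j,k}\frac{d!\,a_ja_k}{(2u_j(x)+2u_k(x))^{d+1}}\ge\frac{d!}{4^{d+1}}\Big(\sum_ja_ju_j(x)^{-(d+1)}\Big)^2 .
\]
Combine this with \eqref{eq:psi} and \eqref{eq:planch}.
\end{proof}

The inequality improves near the boundary. The iteration in the next proof is the hole-filling argument familiar from elliptic regularity theory.

\begin{lem}\label{lem:decay}
Let $0<s\le t$, and let $a_j\ge0$ vanish whenever $|A_j|<t$. Then
\[
\int_{W(v\le s)}\Big(\sum_ja_j\one_{A_j}(x)\Big)^2\dd x\le C(s/t)^c\sum_ja_j^2|A_j| .
\]
\end{lem}

\begin{proof}
Again we may assume that only finitely many $a_j$ are non-zero. Put
\[
S=\sum_ja_ju_j^{-(d+1)},\qquad I(s)=\int_{W(v\le s)}S^2,\qquad\Lambda=\max(3^d,2/c_0).
\]
We claim that there is $q=q(d)<1$ with
\begin{equation}\label{eq:hole}
I(s)\le q\,I(4^d\Lambda s)\qquad\text{whenever }\Lambda s\le t .
\end{equation}
Iterating \eqref{eq:hole} gives $I(s)\le C(s/t)^c\int_WS^2$. The lemma then follows from Lemma~\ref{lem:bessel} and $\one_{A_j}\le3^{d+1}u_j^{-(d+1)}$.

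To prove the claim, let $\mathcal J=\{i:\Lambda s\le|A_i|\le4^d\Lambda s\}$. Fix $x\in\inte W$ with $v(x)\le s$, and fix $j$ with $a_j>0$. Choose $u\in\mathcal U$ with $u(x)\le2$ and $|W(u\le2)|\le s$. For $\tau\in[0,1]$, define the cap
\[
G_\tau=\{y\in W:u_j(y)/u_j(x)+\tau u(y)\le4\}.
\]
The defining affine function is at most $3$ at $x$. Hence $x\in G_\tau$, and $|G_\tau|$ is continuous in $\tau$. Since $G_0\supseteq A_j$, we have $|G_0|\ge t\ge\Lambda s$. Since $G_1\subseteq W(u\le4)$, Lemma~\ref{lem:app}(a) gives $|G_1|\le3^ds\le\Lambda s$. Thus $|G_\tau|=\Lambda s$ for some $\tau$.

By Lemma~\ref{lem:net}(i), there is $i\in\mathcal J$ with $E_i\subseteq G_\tau\subseteq A_i$. Then $x\in A_i$, and $u_j\le4u_j(x)$ on $E_i$. Consequently,
\[
u_j(x)^{-(d+1)}\le4^{d+1}\sum_{i\in\mathcal J}\one_{A_i}(x)\inf_{E_i}u_j^{-(d+1)} .
\]
Multiply by $a_j$ and sum over $j$. With $b_i=\inf_{E_i}S$, we obtain
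\[
S(x)\le4^{d+1}\sum_{i\in\mathcal J}b_i\one_{A_i}(x).
\]
For $i\in\mathcal J$, we have $E_i\subseteq W(2s\le v\le4^d\Lambda s)$. Lemmas~\ref{lem:bessel} and \ref{lem:net}(iv) now give
\[
I(s)\le C\sum_{i\in\mathcal J}b_i^2|A_i|\le C\sum_{i\in\mathcal J}\int_{E_i}S^2\le C\big(I(4^d\Lambda s)-I(s)\big).
\]
This is \eqref{eq:hole} with $q=C/(C+1)$.
\end{proof}

\subsection{Bounds on the scores}

For a finite set $\X\subseteq W$, define
\begin{align*}
Y(x,\X)&=\sum_{k=0}^d\big(\xi_k(x,\X)+|D_xF_k(\X)|\big),\\
Z_j(\X)&=(1+|A_j|)\,\X(A_j)^d\,\one_{\{\X(A_j^-)=0\}} .
\end{align*}

\begin{lem}\label{lem:Z}
If $\X\cup\{x\}\subseteq W$ is in general position, then
\begin{equation}\label{eq:Y}
Y(x,\X)\le C\sum_jZ_j(\X)\one_{A_j}(x)+C(1+|W|)\one_{\{\X(W)\le d\}} .
\end{equation}
If $\X=\PP\cap W$, or if $\X$ consists of $i$ independent uniform points with $|W|/2\le i\le2|W|$, then $\|Z_j(\X)\|_4\le Ce^{-c|A_j|}$.
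\end{lem}

\begin{proof}
The bound \eqref{eq:Y} is clear if $\X(W)\le d$. Otherwise, assign to each $\Phi\in\V(x,\X)$ an index $j$ given by Lemma~\ref{lem:net}(i) for $H_\Phi$. Then $\Phi\cup\{x\}\subseteq A_j$, $|W\cap H_\Phi|\le|A_j|$ and $\X(A_j^-)=0$. At most $\X(A_j)^d$ sets $\Phi$ receive the index $j$, so Lemma~\ref{lem:vis} gives \eqref{eq:Y}.

For both kinds of sample, $\|\X(A_j)^d\|_8\le C(1+|A_j|)^d$ and $\Prob(\X(A_j^-)=0)\le e^{-|A_j^-|/2}$. The moment bound follows from the Cauchy--Schwarz inequality and $|A_j^-|\ge4^{-d}|A_j|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
The operator $\mathcal R$ is a contraction, and a non-zero score is at least $1/d$. Hence $|g(W-x)|\le C\,\E Y(x,\PP\cap W)^2$. We insert \eqref{eq:Y}. Its last term contributes at most
\[
C|W|(1+|W|)^2\,\Prob(\PP(W)\le d)\le Ce^{-c|W|}.
\]
To the sum in \eqref{eq:Y} we apply the deterministic Lemmas~\ref{lem:bessel} and \ref{lem:decay} with $a_j=Z_j$, and then take expectations.

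On $W(v\ge1/\delta)$, only caps with $|A_j|\ge1/\delta$ appear. By Lemmas~\ref{lem:bessel}, \ref{lem:Z} and \ref{lem:count}(iii), they contribute at most
\[
C\sum_{j:|A_j|\ge1/\delta}|A_j|e^{-c|A_j|}\le Ce^{-c/\delta}m .
\]
On $W(v\le\delta)$, we split the sum at $|A_j|=\sqrt\delta$. The smaller caps contribute at most $C\delta^{1/(2d)}m$, by Lemmas~\ref{lem:bessel} and \ref{lem:count}(ii). For the others, Lemma~\ref{lem:decay} with $s=\delta$ and $t=\sqrt\delta$ gives the bound
\[
C\delta^c\sum_j|A_j|e^{-c|A_j|}\le C\delta^cm .
\]
This proves the first assertion. The second is the case $\delta=1$, since $m\ge1$.
\end{proof}

\section{Proofs of the remaining statements}\label{sec:rest}

\subsection{Proof of Proposition \ref{prop:cont}}\label{sec:cont}

For bounded $L\in\LL$, let $\Xi(L)$ be the vector of all $\xi_k(L)$ and $D_k(L)$. Lemma~\ref{lem:Z}, Minkowski's inequality and Lemma~\ref{lem:net}(iii), applied with $W=L$, give
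\begin{equation}\label{eq:four}
\|\Xi(L)\|_4\le C\sum_j\one_{A_j}(0)e^{-c|A_j|}+C\le C(1+1/v(L)).
\end{equation}
Fix $r>0$. We show that there is a function $\eps_r(R)$, tending to zero as $R\to\infty$, such that
\begin{equation}\label{eq:stab}
\Prob\big(\Xi(L)\ne\Xi(L\cap B_R)\big)\le\eps_r(R)\qquad\text{for all bounded }L\in\LL_r .
\end{equation}
We may assume that $R\ge r$ and $L\not\subseteq B_R$. Consider the caps $A_j$ of the body $W=L\cap B_R$, and let $T=cr^{d-1}R$ be the bound in Lemma~\ref{lem:app}(d). Then $|W|\ge T$.

Let $\mathcal E$ be the event that $\PP(W)>d$ and that $\PP(A_j^-)>0$ for all $j$ with $0\in A_j$ and $|A_j|\ge T$. By Lemma~\ref{lem:net}(iii) and $v(W)\ge\omega_dr^d/2$,
\[
\Prob(\mathcal E^c)\le\Prob(\PP(W)\le d)+Cr^{-d}\sup_{s\ge T}se^{-cs}.
\]
This tends to zero as $R\to\infty$, uniformly in $L$.

Suppose that $\mathcal E$ occurs, and let $H\ni0$ be a closed half-space whose interior misses $\PP\cap W$. By Lemma~\ref{lem:net}(i), $|W\cap H|<T$. Hence $L\cap H\subseteq W$ by Lemma~\ref{lem:app}(d). Now \eqref{eq:local} and Lemma~\ref{lem:vis} give $\Xi(L)=\Xi(W)$, which proves \eqref{eq:stab}.

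For bounded $L,L'\in\LL_r$, it follows that
\[
\Prob(\Xi(L)\ne\Xi(L'))\le2\eps_r(R)+|(L\triangle L')\cap B_R| .
\]
Together with \eqref{eq:four}, this shows that $\Xi$ is uniformly continuous in $L^2(\Prob)$ on the bounded members of $\LL_r$. These are dense, so $\Xi(L)=\lim_{R\to\infty}\Xi(L\cap B_R)$ defines a continuous extension. The bound on the norm passes to the limit because $v$ is continuous. \qed

\subsection{Proof of Proposition \ref{prop:lower}}

Let $L\in\LL$ have finite depth. We first show that every visibility pattern can be realized in $L$. Choose orthonormal coordinates in which $L\cap\{y_d\le0\}$ is bounded. By convexity, $A=L\cap\{y_d\le1\}$ is bounded too.

Let $\Y$ be any set of at least $d+1$ points such that $\Y\cup\{0\}$ is in general position and $0\notin\conv\Y$. After applying an invertible linear map to $\Y$, we may assume that $e_d\in\inte\conv\Y$. Choose $\rho>0$ and a bounded neighbourhood of $\Y$ such that $e_d+B_\rho\subseteq\conv\Y'$ for all configurations $\Y'$ in this neighbourhood.

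Let $H=\{y:\langle w,y\rangle\le b\}$, with $b\ge0$, be a half-space whose interior misses $\Y'$. Then $w_d-\rho|w|\ge b$. We may thus normalize $w_d=1$, and obtain $|w|\le1/\rho$ and $b\le1$. Put $T_\eps(y',y_d)=(\eps y',\eps^2y_d)$. Then
\[
T_\eps H=\{y_d\le\eps^2b-\eps\langle w',y'\rangle\}.
\]
For small $\eps$, uniformly in $H$ and $\Y'$, this half-space misses the bounded set $L\cap\{y_d=1\}$. It contains the origin, so convexity gives $L\cap T_\eps H\subseteq A$. Also $T_\eps\Y'\subseteq\inte A$ for small $\eps$. By \eqref{eq:local} and Lemma~\ref{lem:vis}, applied in $L\cap B_R$ for large $R$, we have almost surely
\begin{equation}\label{eq:real}
\PP\cap A=T_\eps\Y'\quad\Longrightarrow\quad D_k(L)=D_0F_k(T_\eps\Y'),\quad\xi_k(L)=\xi_k(0,T_\eps\Y').
\end{equation}
Every neighbourhood of $T_\eps\Y$ has positive probability under the law of $\PP\cap A$. Since $0$ is a vertex of $\conv(T_\eps\Y\cup\{0\})$, it follows that $\mu_k(L)>0$ for all $k$.

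Suppose now that $a^\top\gamma(L)a=0$. Then $\sum_ka_kD_k(L)=0$ almost surely. The add-one costs are continuous at configurations in general position. Thus \eqref{eq:real} gives, for all small $\eps$,
\[
0=\sum_{k=0}^da_kD_0F_k(T_\eps\Y)=\sum_{k<d}a_kD_0F_k(\Y)+a_d\,\eps^{d+1}D_0F_d(\Y).
\]
As $D_0F_d(\Y)<0$, we conclude that $a_d=0$ and $\sum_{k<d}a_kD_0F_k(\Y)=0$.

Face numbers are affine invariant, and $\Y$ was arbitrary. Hence adding a point in general position to a set of at least $d+1$ points never changes $\sum_{k<d}a_kf_k$. Every simplicial polytope can be perturbed into general position and then built from a simplex by adding one vertex at a time. Therefore $a\in\NN$.

Now let $a\notin\NN$. By Lemma~\ref{lem:count}(i), there is $c_1=c_1(d)>0$ such that $|W(c_1\le v\le1)|\ge m(W)/2$. Let $x$ belong to this set. By Lemma~\ref{lem:app}(c), a linear map of determinant one sends $W-x$ into the compact set $\{L\in\LL_r:v(L)\le1\}$, where $r=r(d)$. On this compact set, the functions $a^\top\gamma(L)a$ and $\mu_k(L)$ are continuous and positive, and hence bounded away from zero. They are non-negative everywhere, so \eqref{eq:density} completes the proof. \qed

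\subsection{Proof of Lemma \ref{lem:depois}}

Let $X_1,X_2,\dots$ be independent and uniform in $W=W_n$, and put $\Y_i=\{X_1,\dots,X_i\}$. Let $N$ be an independent Poisson variable with mean $n$. We take $\mathcal B_n=\Y_n$ and $\PP_n=\Y_N$. Write $m=m(W_n)$ and
\[
\Delta_i=F_k(\Y_{i+1})-F_k(\Y_i),\qquad\bar\Delta_i=\E[\Delta_i\mid X_1,\dots,X_i].
\]
For $n/2\le i\le2n$, Lemmas~\ref{lem:Z}, \ref{lem:bessel} and \ref{lem:count}(iii) give
\[
\E\Delta_i^2\le\frac Cn\sum_j|A_j|\,\E Z_j(\Y_i)^2\le\frac{Cm}n,\qquad
\|\bar\Delta_i\|_2\le\frac Cn\sum_j|A_j|\,\|Z_j(\Y_i)\|_2\le\frac{Cm}n .
\]
The variables $\Delta_i-\bar\Delta_i$ are martingale differences. For $n/2\le l\le2n$, we therefore have
\[
\E(F_k(\Y_l)-F_k(\Y_n))^2\le C|l-n|\,m/n+C(l-n)^2m^2/n^2 .
\]
We average over $l=N$. Since $0\le F_k(\Y_l)\le l^d+n$, the event $N\notin[n/2,2n]$ contributes at most $Ce^{-cn}$. The total is at most $C(mn^{-1/2}+m^2/n)$. Finally, $m\le Cn^{1-1/d}$ by Lemma~\ref{lem:app}(b), and $d\ge2$. \qed

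\appendix
\section{Results on convex sets}\label{app}

The following facts are variants of standard ones. We write $A^\circ$ for the polar body. The classical inequalities used in the proof can be found in \citet{Schn}.

\begin{lem}\label{lem:app}
Let $W$ be a convex body.
\begin{itemize}
\item[(a)] If $u$ is affine with $\min_Wu=1$, and $1<s\le t$, then $|W(u\le t)|\le\big(\frac{t-1}{s-1}\big)^d|W(u\le s)|$.
\item[(b)] If $A\subseteq W$ is a convex body and $t>0$, then $|A\cap W(v\le t)|\le C(t/|A|)^{1/d}|A|$.
\item[(c)] Let $x\in\inte W$, and let $\theta(x)$ be the largest volume of a centred ellipsoid in $W-x$. Then $v(x)|(W-x)^\circ|\le\omega_d^2$ and $c\,v(x)\le\theta(x)\le2v(x)$.
\item[(d)] Let $L\in\LL_r$ and $R\ge r$, and let $H\ni0$ be a closed half-space. If $L\cap H\not\subseteq B_R$, then $|L\cap H\cap B_R|\ge cr^{d-1}R$. Moreover, $v:\LL\to(0,\infty]$ is continuous.
\item[(e)] For every convex body $A$, the set $A-A$ lies in a centred ellipsoid of volume at most $C|A|$.
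\end{itemize}
\end{lem}

\begin{proof}
(e) The Rogers--Shephard inequality gives $|A-A|\le4^d|A|$. By John's theorem, the symmetric body $A-A$ lies in a centred ellipsoid of volume at most $d^{d/2}|A-A|$.

(a) The homothety with ratio $(s-1)/(t-1)$, centred at a minimizer of $u$, maps $W(u\le t)$ into $W(u\le s)$.

(b) Put $s=(3t/|A|)^{1/d}$. We may assume that $s<1$. Let $z$ be the centroid of $A$. For $y\in A$, the point $x=(1-s)y+sz$ is the centroid of $(1-s)y+sA\subseteq W$. A half-space containing the centroid of a convex body contains at least the fraction $1/e$ of its volume \citep{Gru60}. Hence $v(x)\ge s^d|A|/e>t$. The points of $A$ not of this form have volume at most $ds|A|$.

(c) Let $A=(W-x)^\circ$, and let $z$ be its centroid. If $y\in W-x$ and $\langle y,z\rangle\ge0$, then $\langle y,w-z\rangle\le1$ for all $w\in A$. Hence $v(x)\le|(A-z)^\circ|$, which is at most $\omega_d^2/|A|$ by the Blaschke--Santal\'o inequality. Since $0\in A$, part (e) gives a centred ellipsoid $E\supseteq A$ with $|E|\le C|A|$. Then $E^\circ\subseteq W-x$, and so $\theta(x)\ge c/|A|\ge c\,v(x)$. Finally, a half-space containing $x$ contains at least half of every ellipsoid centred at $x$.

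(d) The convex set $L\cap H\cap B_R$ contains a half-ball of radius $r$ centred at the origin and a point of norm $R$. This gives the volume bound.

For continuity, it suffices to show that $|L\cap H_e|$ is jointly continuous in $L$ and the unit vector $e$, where $H_e=\{y:\langle e,y\rangle\ge0\}$, since the sphere is compact. Let $L_n\to L$ in some $\LL_r$ and $e_n\to e$. Then $|L_n\cap H_{e_n}\cap B_R|\to|L\cap H_e\cap B_R|$ for every $R$. This settles the case $|L\cap H_e|=\infty$. Otherwise, choose $R\ge r$ with $cr^{d-1}R>|L\cap H_e|$. The volume bound shows that $L\cap H_e$, and eventually $L_n\cap H_{e_n}$, are contained in $B_R$. The volumes therefore converge.
\end{proof}

\end{document}
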